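\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Main Theorem A}
\newtheorem*{thmB}{Main Theorem B}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
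\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\title[Subgroups approximable by lattices]
{Subgroups of semisimple Lie groups approximable by lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected semisimple Lie group with trivial center and no compact
factors, and give its closed subgroups the Chabauty topology. A closed subgroup
$\Lambda$ with Zariski closure $\bL$ will be called thin if its intersection
with $[\bL^\circ,\bL^\circ](\R)$ does not have finite covolume in that group.
We prove that a limit of congruence lattices is never thin. In particular, a
Zariski dense limit is a lattice. The lattices may run through infinitely many
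commensurability classes. In real rank at least $2$ the same holds for limits
of irreducible nonuniform lattices and, outside the types $A_n$, $D_4$, $E_6$,
for limits of arbitrary irreducible lattices.

Gelander has asked for all limits of lattices in $\SL_3(\R)$. We list the limits
of nonuniform lattices up to commensurability. Cocompact congruence lattices add
their own nonthin subgroups, the circle group, diagonal groups given by the limit
points of Salem numbers, and at most one further family of virtually abelian
groups. That family is empty if the relative Lehmer conjecture holds.
\end{abstract}

\maketitle

\section{Preface}

Chabauty \cite{Ch} put a topology on the set of closed subgroups of a locally
compact group in order to take limits of lattices. On the real line such a limit
is a lattice, the trivial group, or the whole line. Hamrouni and Hofmann
\cite{HH} found all locally compact groups which are, like the line, limits of
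their own infinite cyclic discrete subgroups. A semisimple Lie group is never a
limit of discrete subgroups \cite{To,Ku}. For such a group the question is
therefore which of its \emph{subgroups} can be reached. Gelander
\cite[\S1.1]{Ge} posed this problem for the lattices of $\SL_3(\R)$, and he
suggested that it might be more accessible for groups whose lattices are known
to have the congruence subgroup property.

Two special situations are understood. If we stay among the congruence subgroups
of one fixed lattice, then Nori's strong approximation theorem \cite{No} governs
the limits. If we conjugate at random the lattices of a higher rank simple group,
with covolumes tending to infinity, then the limit is trivial \cite{ABB}. In an
arbitrary sequence, however, both the conjugating element and the
commensurability class vary freely. The limit need not be discrete, and a
discrete limit need not lie in any lattice.

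Our main observation is that, as long as the trace fields have bounded degree,
one auxiliary algebraic group over $\Q$ maps to all the rational structures in
the sequence at once. It is then enough to apply strong approximation to this
one group. When the degree is unbounded, the arithmetic Margulis lemma of
\cite{FHR} makes the limit virtually abelian, and Salem numbers appear, as they
do in the work of Fr\k{a}czyk and Pham \cite{FP} on short geodesics.

The results are collected in Main Theorem A, for general $G$, and in Main
Theorem B, for $\SL_3(\R)$. Remark \ref{r:left} says which part of Gelander's
problem they leave open.

\section{Preliminaries}

\subsection{Basic concepts and definitions}

Throughout, $G$ is a connected semisimple Lie group with trivial center and no
compact factors, and $\g$ is its Lie algebra. We regard $G$ as the identity
component of $\bG(\R)$, where $\bG=\Aut(\g)^\circ$. The Chabauty space $\Sub(G)$
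is compact and metrizable. We have $\Gamma_n\to\Lambda$ if and only if every
element of $\Lambda$ is a limit of elements $\gamma_n\in\Gamma_n$, and every
cluster point of a sequence $\gamma_n\in\Gamma_n$ lies in $\Lambda$. All
lattices of $G$ are assumed irreducible.

For an algebraic group $\bM$ we write $\bM'=[\bM^\circ,\bM^\circ]$. This group is
connected and its radical is unipotent. We call $\bM$ reductive if $\bM^\circ$
is. The Zariski closure in $\bG$ of a subgroup named $\Lambda$ is always denoted
by $\bL$.

\begin{defn}
A closed subgroup $\Lambda$ of $G$ is \emph{thin} if the space
$\bL'(\R)/(\Lambda\cap\bL')$ carries no invariant probability measure.
\end{defn}

Thinness depends only on the commensurability class. A Zariski dense discrete
subgroup is thin exactly when it is not a lattice.

We use the standard theory of arithmetic groups \cite{PlR,Mo}. An arithmetic
lattice $\Gamma$ comes with a simple Lie algebra $\h$ over $\Q$ and a
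decomposition $\h\otimes\R=\g\oplus\mathfrak k$, where $\mathfrak k$ is compact.
Put $\bH=\Aut(\h)^\circ$. The projection $p\colon\bH\to\bG$ is injective on
$\bH(\Q)$. By \cite{Bo} it identifies $\Gamma$ with an arithmetic subgroup of
$\bH(\Q)$, so $\Gamma$ preserves a $\Z$-lattice in $\h$. The centroid $k$ of $\h$
is the \emph{trace field} of $\Gamma$, and
\[d(\Gamma)=[k:\Q]\]
is its \emph{degree}. We have $d(\Gamma)\le\dim\h\le d(\Gamma)\dim\g$. If
$\mathfrak k\ne0$, then $\Gamma$ is cocompact and consists of semisimple elements.

The \emph{congruence topology} on the rational points of a $\Q$-group is the one
induced by the finite adeles. Morphisms over $\Q$ are continuous for it, and the
closure of an arithmetic subgroup is arithmetic. Let $\til\bH\to\bH$ be the
simply connected cover and let $\til\Gamma$ be the preimage of $\Gamma$ in
$\til\bH(\Q)$. We denote by $c(\Gamma)$ the index of $\til\Gamma$ in its
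congruence closure. Then $\Gamma$ is a \emph{congruence lattice} if
$c(\Gamma)=1$, that is, if $\til\Gamma$ contains a congruence subgroup.

\begin{defn}
A closed subgroup of $G$ is \emph{approximable} if it is a limit of congruence
lattices.
\end{defn}

The congruence condition will enter only through the following fact.

\begin{prop}\label{p:csp}
Let $(\Gamma_n)$ be a sequence of lattices satisfying one of these conditions:
\begin{itemize}
\item[\rm(a)] all $\Gamma_n$ are congruence lattices;
\item[\rm(b)] $G$ has real rank at least $2$, and all $\Gamma_n$ are nonuniform;
\item[\rm(c)] $G$ has real rank at least $2$, and $\g\otimes\C$ has no factor of
type $A_m$, $D_4$ or $E_6$.
\end{itemize}
Then the $\Gamma_n$ are arithmetic, and $c(\Gamma_n)$ is bounded along every
subsequence of bounded degree. In case {\rm(b)} the degrees are bounded.
\end{prop}

\begin{proof}
Case (a) is clear. In the other two cases the lattices are arithmetic by Margulis
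\cite{Ma}. Moreover, the congruence kernel of $\til\bH$ is known to be finite in
these cases, of order at most the number of roots of unity in $k$; see the survey
\cite{PR}. This order bounds $c(\Gamma)$, and it is bounded in terms of
$d(\Gamma)$. For a nonuniform lattice we have $\mathfrak k=0$, so
$d(\Gamma)\le\dim\g$.
\end{proof}

\subsection{Some examples}

\begin{example}
A finitely generated subgroup of a free group is an intersection of subgroups of
finite index \cite{Ha}. So every Schottky subgroup of a free lattice in
$\mathrm{PSL}_2(\R)$ is a limit of lattices. Thus thin limits do occur if no
condition is imposed.
\end{example}

\begin{example}\label{e:affine}
Let $\SL_2(\R)\ltimes\R^2$ be the group of matrices in $\SL_3(\R)$ with last row
$(0,0,1)$. Its subgroup $\SL_2(\Z)\ltimes\Z^2$ is an intersection of congruence
subgroups of $\SL_3(\Z)$. Conjugating by $\mathrm{diag}(t,t,t^{-2})$ with
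$t\to0$, we see that the nondiscrete group $\SL_2(\Z)\ltimes\R^2$ is approximable.
\end{example}

\begin{example}\label{e:two}
No nontrivial power of $\mathrm{diag}(2,1,\frac12)$ lies in a lattice of
$\SL_3(\R)$, because $2$ is not a unit. We shall see that the group generated by
this matrix is nevertheless approximable.
\end{example}

\section{The class of approximable subgroups}

\subsection{Preservation properties}

\begin{lem}\label{l:pres}
\begin{itemize}
\item[\rm(CL)] The approximable subgroups form a closed subset of $\Sub(G)$ which
is invariant under $\Aut(G)$. So do the limits of nonuniform congruence lattices.
\item[\rm(BI)] If $T_n\le\Gamma_n$ has index at most $J$, and if $T_n\to T$ and
$\Gamma_n\to\Lambda$, then $T$ has index at most $J$ in $\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
(CL) Each set is the closure of an invariant set.

(BI) Approximate $J+1$ given elements of $\Lambda$ by elements of $\Gamma_n$. Two
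of the approximants lie in the same coset of $T_n$, and the same pair of indices
occurs for infinitely many $n$. The two limits lie in the same coset of $T$.
\end{proof}

\section{The case of unbounded degree}

Fix a point $x$ in the symmetric space of $G$, and let $|g|$ be the distance from
$x$ to $gx$. The following result of Fr\k{a}czyk, Hurtado and Raimbault
\cite{FHR} rests on Breuillard's height gap theorem \cite{Br}.

\begin{prop}[Arithmetic Margulis Lemma]\label{p:fhr}
There is an $\varepsilon>0$, depending only on $G$, such that in every arithmetic
lattice $\Gamma$ the elements with $|\gamma|\le\varepsilon\,d(\Gamma)$ generate a
virtually nilpotent group.
\end{prop}

\begin{cor}\label{c:wild}
Let $\Gamma_n\to\Lambda$ be arithmetic lattices with $d(\Gamma_n)\to\infty$, and
let $r_n\to\infty$. After passing to a subsequence, there are abelian groups
$T_n\le\Gamma_n$ which converge to a subgroup of finite index in $\Lambda$. They
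consist of semisimple elements, and each $T_n$ is generated by finitely many
elements with $|\gamma|\le r_n$. In particular, $\Lambda$ is virtually abelian,
and hence is not thin.
\end{cor}

\begin{proof}
There is a $J$, depending only on $\dim\g$, such that every virtually solvable
subgroup of $\GL(\g\otimes\C)$ has a triangularizable subgroup of index at most
$J$ \cite[3.6 and 10.11]{Weh}. Let $\Gamma_n^*$ be generated by the
$\gamma\in\Gamma_n$ with $|\gamma|\le\min\{\varepsilon\,d(\Gamma_n),r_n/2J\}$.
Then $\Gamma_n^*\to\Lambda$. By Proposition \ref{p:fhr}, $\Gamma_n^*$ has a
triangularizable subgroup $T_n$ of index at most $J$, and $T_n$ is generated by
words of length less than $2J$. For large $n$ all elements of $\Gamma_n$ are
semisimple. Commutators in $T_n$ are unipotent, so $T_n$ is abelian. Now apply
(BI).
\end{proof}

\section{Necessary conditions}

\subsection{Background on strong approximation}

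\begin{lem}\label{l:fg}
Let $E\le\GL_m(\C)$ be a group in which all eigenvalues are algebraic of bounded
degree. Then $E$ has a finitely generated subgroup with the same Zariski closure.
\end{lem}

\begin{proof}
Let $\bM$ be the Zariski closure of $E$. Choose a finitely generated subgroup
which meets every component of $\bM$ and whose closure $\bM_1$ has maximal
dimension. Adjoining an element of $E$ does not change $\bM_1^\circ$. Hence
$\bM_1^\circ$ is normal in $\bM$, and every $g\in E$ has finite order modulo
$\bM_1^\circ$. In a faithful representation of $\bM/\bM_1^\circ$, the eigenvalues
of $g$ are monomials in its original eigenvalues. So they are roots of unity of
bounded degree. Thus $\bM/\bM_1^\circ$ has finite exponent and is finite. It
follows that $\bM_1=\bM$.
\end{proof}

A connected algebraic group will be called \emph{simply connected} if its radical
is unipotent and its Levi factor is simply connected. We need the following case
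of \cite[Theorem 5.4]{No}.

\begin{prop}[Nori]\label{p:nori}
Let $\bD$ be a perfect simply connected $\Q$-group. A finitely generated Zariski
dense subgroup of an arithmetic subgroup of $\bD$ has open closure in the finite
adelic points of $\bD$.
\end{prop}

\begin{cor}\label{c:sa}
Let $\bD$ be a simply connected $\Q$-group, and let $E$ be a Zariski dense
subgroup of an arithmetic subgroup. Then the congruence closure $\overline E$ of
$E$ in $\bD(\Q)$ is arithmetic.
\end{cor}

\begin{proof}
Let $\Theta$ be an arithmetic subgroup containing $\overline E$. The last term
$\bD_\infty$ of the derived series of $\bD$ is perfect and simply connected, and
$\bD/\bD_\infty$ is unipotent. Some term of the derived series of $E$ is Zariski
dense in $\bD_\infty$. By Lemma \ref{l:fg} and Proposition \ref{p:nori},
$\overline E\cap\bD_\infty$ has finite index in $\Theta\cap\bD_\infty$. The image
of $E$ in the unipotent group $\bD/\bD_\infty$ is Zariski dense, so it has finite
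index in the image of $\Theta$. Hence $\overline E$ has finite index in $\Theta$.
\end{proof}

\subsection{Two key lemmas}

For the rest of this section, $\Gamma_n\to\Lambda$ is a sequence of arithmetic
lattices \emph{of bounded degree}. We write $\h_n$, $\bH_n$, $p_n$ for the data
attached to $\Gamma_n$.

\begin{lem}\label{l:eigen}
Let $\gamma_n\in\Gamma_n$ converge to $g$. Then the characteristic polynomials of
the $\gamma_n$ on $\h_n$ form a finite set. The eigenvalues of $\Ad g$ are
algebraic of degree at most $\max_n\dim\h_n$, and they agree with those of
$\Ad\gamma_n$ for large $n$. If $\bL$ is reductive, then $\Lambda$ is discrete.
\end{lem}

\begin{proof}
The polynomials are monic and integral of bounded degree. Their roots are bounded
on $\g$ by convergence, and have modulus $1$ on the compact part. This gives the
first two assertions. By continuity, the identity component of $\Lambda$ consists
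of unipotent elements. It is normal in $\Lambda$, so it lies in the unipotent
radical of $\bL$.
\end{proof}

By a \emph{marking} we mean a finitely generated free group $F$ together with
homomorphisms $\rho_n\colon F\to\Gamma_n$ which converge pointwise to a
homomorphism $\rho\colon F\to\Lambda$ whose image is Zariski dense in $\bL$.
Markings exist by Lemmas \ref{l:fg} and \ref{l:eigen}. Any convergent sequence
$\gamma_n\in\Gamma_n$ can be added to a marking as a new free generator.

\begin{lem}[First Key Lemma]\label{l:key1}
For every marking there are
\begin{itemize}
\item[\rm(i)] a linear algebraic $\Q$-group $\bP$ and a homomorphism
$u\colon F\to\bP(\Q)$ whose image is Zariski dense and lies in an arithmetic
subgroup,
\item[\rm(ii)] $\Q$-morphisms $\sigma_n\colon\bP\to\bH_n$ with $\sigma_nu=\rho_n$,
\item[\rm(iii)] an $\R$-morphism $\pi\colon\bP\to\bG$ with $\pi u=\rho$ and
$\pi(\bP)=\bL$,
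\end{itemize}
such that $p_n\sigma_n\to\pi$ in a finite dimensional space of polynomial maps
from $\bP$ to $\End(\g)$.
\end{lem}

\begin{proof}
Let $B$ be the image of the group algebra $\Q[F]$ in the product
\[\prod_n\End_\Q(\h_n)\]
under the $\rho_n$, and let $u\colon F\to B^\times$ be the natural map. The
algebra $B$ is finitely generated. It satisfies a polynomial identity, because
the dimensions of the $\h_n$ are bounded. For each $w\in F$ the element $u(w)$ is
algebraic over $\Q$, because by Lemma \ref{l:eigen} one polynomial annihilates
all the $\rho_n(w)$. By Shirshov's theorem \cite[\S4.2]{Ro}, a finitely generated
algebra with a polynomial identity is finite dimensional if all words in its
generators are algebraic. Hence $\dim_\Q B<\infty$.

In particular, $B$ embeds in the product of finitely many of the factors, and in
each factor $F$ preserves a $\Z$-lattice. So (i) holds for the Zariski closure
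$\bP$ of $u(F)$ in the $\Q$-group $B^\times$. The $n$-th projection $\sigma_n$ of
$B$ maps $u(F)$, and therefore $\bP$, into $\bH_n$. This gives (ii).

Restriction to $\g$ yields algebra homomorphisms
$p_n\sigma_n\colon B\otimes\R\to\End(\g)$. They converge on the spanning set
$u(F)$, so they converge to an algebra homomorphism $\pi$ with $\pi u=\rho$. The
group $\pi(\bP)$ is Zariski closed and $\rho(F)$ is dense in it. This gives (iii).
\end{proof}

\begin{lem}[Second Key Lemma]\label{l:key2}
Suppose in addition that $c(\Gamma_n)\le c$ for all $n$. Then $\bP'$ has an
arithmetic subgroup $\Delta$ such that $\sigma_n(\Delta)\subseteq\Gamma_n$ for all
$n$. Consequently $\pi(\Delta)\subseteq\Lambda$.
\end{lem}

\begin{proof}
Let $j\colon\bD\to\bP'$ be the simply connected cover, which is a central
$\Q$-isogeny. Choose an arithmetic subgroup $\Theta$ of $\bD$ and put
$E=\Theta\cap j^{-1}(u(F))$. The group $u(F)\cap\bP'$ contains the commutator
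group of $u(F)\cap\bP^\circ$, so it is Zariski dense in $\bP'$. It contains
$j(E)$ with finite index, because $j(\Theta)$ is arithmetic. Therefore $E$ is
Zariski dense in $\bD$. By Corollary \ref{c:sa}, its congruence closure
$\overline E$ is arithmetic.

Since $\bD$ is simply connected, $\sigma_nj$ has a unique lift
$\til\sigma_n\colon\bD\to\til\bH_n$, and uniqueness shows that the lift is defined
over $\Q$. It maps $E$ into $\til\Gamma_n$. By continuity it maps $\overline E$
into the congruence closure of $\til\Gamma_n$. Hence
\[E_n=\overline E\cap\til\sigma_n^{-1}(\til\Gamma_n)\]
has index at most $c$ in $\overline E$. Arithmetic groups are finitely generated,
so $\overline E$ has only finitely many subgroups of index at most $c$. Thus
$\Delta=j(\bigcap_nE_n)$ is arithmetic, and $\sigma_n(\Delta)\subseteq\Gamma_n$.
The last assertion follows from $p_n\sigma_n\to\pi$.
\end{proof}

\subsection{Necessity}

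\begin{thm}\label{th:notthin}
If $d(\Gamma_n)$ and $c(\Gamma_n)$ are bounded, then $\Lambda$ is not thin.
\end{thm}

\begin{proof}
Choose a marking and let $\Delta$ be as in Lemma \ref{l:key2}. The group $\bP'$
has no nontrivial characters, so $\Delta$ is a lattice in $\bP'(\R)$ by the
theorem of Borel and Harish-Chandra. Since $\pi(\bP')=\bL'$, the group
$L_1=\pi(\bP'(\R))$ is open and of finite index in $\bL'(\R)$. The invariant
probability measure on $\bP'(\R)/\Delta$ pushes forward to one on
$L_1/(\Lambda\cap L_1)$. The assertion follows.
\end{proof}

The next result does not require a bound on $c(\Gamma_n)$.

\begin{prop}\label{p:reductive}
Suppose that $\bL$ is reductive and that $\Lambda$ is not thin. Then, for every
large $n$, a subgroup of finite index in $\Lambda$ lies in a conjugate of
$\Gamma_n$.
\end{prop}

\begin{proof}
(i) We first show that $\Lambda$ is finitely generated. It is discrete by Lemma
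\ref{l:eigen}, so $\Theta=\Lambda\cap\bL'$ is a lattice in the semisimple group
$\bL'(\R)$. This lattice is Zariski dense, as it contains the commutator group of
$\Lambda\cap\bL^\circ$. Let $\mathbf Z$ be the center of $\bL^\circ$. In
$(\bL^\circ/\mathbf Z)(\R)$ the normalizer of the image of $\Theta$ is discrete,
so it contains that image with finite index. Hence
$\Theta\cdot(\Lambda\cap\mathbf Z)$ has finite index in $\Lambda$. Both factors
are finitely generated.

(ii) Choose a marking with $\rho(F)=\Lambda$. Let $\bP=\bM\ltimes\bR$ be a Levi
decomposition over $\Q$, with $\bR$ the unipotent radical. The projection $\Phi$
of $u(F)$ to $\bM$ lies in an arithmetic subgroup of $\bM$. So $\sigma_n$ maps a
subgroup of finite index in $\Phi$ into $\Gamma_n$. Since $\bL$ is reductive, we
have $\pi(\bR)=1$ and $\pi(\Phi)=\Lambda$.

It remains to see that $p_n\sigma_n|_\bM$ is conjugate under $G$ to $\pi|_\bM$ for
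large $n$. The morphisms $\bM\to\bG$ in a given finite dimensional space of
polynomial maps form a real algebraic variety. We may take this space to be
invariant under conjugation by $G$. A tangent vector to the variety at $\pi|_\bM$
is an algebraic $1$-cocycle of $\bM$ with values in $\g$. It is a coboundary,
because $\bM$ is reductive. By Weil's implicit function argument \cite{We}, the
$G$-orbit of $\pi|_\bM$ is therefore a neighborhood of $\pi|_\bM$ in the variety.
\end{proof}

\section{Sufficient conditions}

We use the following consequence of Chevalley's theorem on units; see
\cite[Chapter 4]{Se}.

\begin{prop}\label{p:solv}
Every virtually solvable subgroup of $\GL_m(\Z)$ is closed in the congruence
topology.
\end{prop}

\begin{thm}\label{th:suff}
Let $\Lambda$ be a nonthin subgroup of an arithmetic lattice $\Gamma$. Then
$\Lambda$ has finite index in a limit of congruence lattices commensurable with
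$\Gamma$. Every virtually solvable subgroup of $\Gamma$ is itself such a limit.
\end{thm}

\begin{proof}
Fix a $\Gamma$-invariant $\Z$-lattice in $\h$, and let $\Gamma(m)\le\bH(\Q)$ be the
principal congruence subgroup of level $m$ in its stabilizer. For any
$\Lambda\le\Gamma$, the groups $\Lambda\cdot(\Gamma(m!)\cap G)$ are lattices. They
are congruence lattices, because $\til\bH(\R)$ is connected and so maps into $G$.
They decrease, so they converge to their intersection. This intersection lies
between $\Lambda$ and its congruence closure $\overline\Lambda$ in $\bH(\Q)$.
Proposition \ref{p:solv} now gives the second assertion. For the first we must
show that $\Lambda$ has finite index in $\overline\Lambda$.

Let $\bM$ be the Zariski closure of $\Lambda$ in $\bH$. It is a $\Q$-group with
$p(\bM')=\bL'$. The image of $\Lambda$ in $(\bM/\bM')(\R)$ is discrete. The image of
$\Lambda\cap p^{-1}(\bL')$ is also relatively compact, since $p$ has compact
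kernel on real points. So $\Lambda\cap\bM'$ has finite index in
$\Lambda\cap p^{-1}(\bL')$, and is therefore a lattice in $\bL'(\R)$. It follows
that $\Lambda\cap\bM'$ has finite index in the discrete group
$\overline\Lambda\cap\bM'$. On the other hand, $\Lambda$ and $\overline\Lambda$ have
the same image in the virtually abelian group $\bM/\bM'$, by Proposition
\ref{p:solv}. This proves the claim.
\end{proof}

Proposition \ref{p:csp}, Corollary \ref{c:wild}, Theorem \ref{th:notthin},
Proposition \ref{p:reductive} and Theorem \ref{th:suff} together give our first
main result.

\begin{thmA}
Let $\Lambda$ be the limit of a sequence of lattices of $G$ which satisfies
{\rm(a)}, {\rm(b)} or {\rm(c)} of Proposition \ref{p:csp}. Then $\Lambda$ is not
thin. In particular, if $\Lambda$ is Zariski dense, then it is a lattice.

Further, consider a closed subgroup of $G$ which has reductive Zariski closure and
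is not virtually abelian. It is commensurable with an approximable subgroup if and
only if it is commensurable with a nonthin subgroup of an arithmetic lattice.
\end{thmA}

For example, the first part applies to every limit of lattices in
$\mathrm{PSp}_{2m}(\R)$ with $m\ge2$, and in every noncompact real form of $E_7$ or
$E_8$.

\section{Complement: The limits of lattices in $\SL_3(\R)$}

\subsection{The list}

Now let $G=\SL_3(\R)$. We call two closed subgroups \emph{equivalent} if they
become commensurable after an automorphism of $G$ is applied to one of them. Let
$N$ be the upper unitriangular group and $U$ its center. Put
$a(\lambda)=\mathrm{diag}(\lambda,\lambda^{-2},\lambda)$, and let $\SO(2)$ rotate the
first and third coordinates. Thus $a(\lambda)$ centralizes both $U$ and $\SO(2)$.

For $\theta>1$ let $W(\theta)=\theta^\Z$, and let $W(1)=(0,\infty)$. We write
$A(\theta)$ for the group of diagonal matrices in $G$ with entries in $W(\theta)$.

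A \emph{Salem number} is an algebraic integer $\tau>1$ of degree at least $4$ which
is conjugate to $\tau^{-1}$, and whose other conjugates have modulus $1$. Powers of
Salem numbers are Salem numbers. Let $\Sigma\subseteq[1,\infty)$ be the set of
their accumulation points. It contains every Pisot number, and in particular every
integer greater than $1$ \cite{Sa}.

We consider the following types of subgroups.
\begin{itemize}
\item[(1)] The nonthin subgroups of lattices.
\item[(2)] The closed subgroups of $N$.
\item[(3)] The groups $\Delta\ltimes\R^2$, where $\Delta$ is $\SL_2(\Z)$ or is
generated by a hyperbolic element of $\SL_2(\Z)$.
\item[(4)] The closed subgroups of $\langle a(\epsilon)\rangle N$, with
$\epsilon>1$ a real quadratic unit, whose intersection with $N$ is contained in
$U$ or is cocompact in $N$.
\item[(5)] The group $\SO(2)$.
\item[(6)] The closed subgroups of $A(\theta)$, with $\theta\in\Sigma$.
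\end{itemize}

\begin{defn}\label{d:exc}
Let $\Sigma_0$ be the set of limits $\theta$ of Salem numbers $\tau_n$ such that
either $\theta=1$, or $\cos(2\pi/m_n)\in\Q(\tau_n)$ for some integers
$m_n\to\infty$. A closed subgroup is \emph{exceptional} if it is equivalent to a
subgroup of $a(W(\theta))\times\SO(2)$ or of $a(W(\theta))\times U$ for some
$\theta\in\Sigma_0$.
\end{defn}

Let $\hgt$ denote the absolute logarithmic height. The relative Lehmer conjecture
(see \cite{AZ}) asserts that
$\hgt(\alpha)\ge c/[\Q^{\rm ab}(\alpha):\Q^{\rm ab}]$, with an absolute constant
$c>0$, for all nonzero algebraic $\alpha$ other than roots of unity. In the
situation of Definition \ref{d:exc} it gives $\log\tau_n\ge c$ and
$\log\tau_n\ge c\,\varphi(m_n)/2$. So it implies that there are no exceptional
subgroups.

We recall the arithmetic structures on $G$ \cite{Mo}. The group $\til\bH$ is either
the norm one group of a central simple $\Q$-algebra of degree $3$, or comes from a
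special unitary group. In the unitary case $k$ is totally real, and the unitary
group belongs to a central simple algebra of degree $3$ over a quadratic extension
$K\subseteq\R$ of $k$. It is compact at all nonidentical places of $k$. The
nonuniform lattices belong to $\SL_3$ over $\Q$, or to the group $\SU_3$ of the
antidiagonal form over a real quadratic field.

The center of $\til\bH$ has exponent $3$. So every cube in $\Gamma$ lies in
$\til\Gamma$, which we now regard as a subgroup of $G$. In the unitary case the
eigenvalues of $\gamma\in\til\Gamma$ on $\C^3$ are algebraic integers of degree at
most $3$ over $K$, and they have the following property.
\begin{itemize}
\item[$(*)$] An automorphism of $\overline\Q$ which fixes $k$ pointwise maps the
eigenvalues of $\gamma$ to those of $\gamma$ or of $\gamma^{-1}$. Every other
automorphism maps them into the unit circle.
\end{itemize}

\begin{lem}\label{l:hyp}
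Let $h\in\SL_2(\R)$ be hyperbolic. If $v\ne0$ lies in a discrete $h$-invariant
subgroup of $\R^2$, then $v$ and $hv$ are linearly independent. A closed cocompact
$h$-invariant subgroup of $\R^2$ is a lattice or all of $\R^2$.
\end{lem}

\begin{proof}
An eigenvector would be contracted to $0$ by the powers of $h$ or of $h^{-1}$. If
the subgroup were isomorphic to $\R\times\Z$, then $h$ would act on the quotient by
the invariant line with eigenvalue $\pm1$.
\end{proof}

\subsection{Sufficiency}

\begin{prop}\label{p:list}
Every group of type {\rm(1)--(6)} is commensurable with a limit of congruence
lattices. These lattices can be chosen nonuniform for the types {\rm(2)--(4)} and
for nonthin subgroups of nonuniform lattices.
\end{prop}

\begin{proof}
We use (CL) and Theorem \ref{th:suff} throughout; the latter settles type (1).
Note that a subgroup of $\til\bH(\Q)$ lies in an arithmetic lattice as soon as it
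has a subgroup of finite index which does.

(2) The lattices of $N$ are dense in $\Sub(N)$ \cite{BHK}. Each is the image of a
lattice in $N(\Q)$ under an automorphism of $N$. Rational automorphisms are dense
in $\Aut(N)=\GL_2(\R)\ltimes\R^2$, so the lattices in $N(\Q)$ are dense in
$\Sub(N)$. They are approximable by Theorem \ref{th:suff}.

(3) Conjugate $\Delta\ltimes\Z^2$ as in Example \ref{e:affine}.

(4) Use the rational structure $\SU_3$ over $\Q(\epsilon)$. In it $N$ is a
$\Q$-subgroup and $a(\epsilon^2)$ is integral. By (2), and after passing to a
subgroup of finite index, we may assume that $\Lambda=\langle bz\rangle M$. Here
$M=\Lambda\cap N$, the element $b$ is a nontrivial power of $a(\epsilon^2)$, and
$z\in N$. Since $b$ acts hyperbolically on $N/U$, conjugation by an element of $N$
makes $z\in U$.

If $M\subseteq U$, we approximate $z$ by points of $U(\Q)$, and $M$ by cyclic
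subgroups of $U(\Q)$. The resulting abelian groups are approximable.

Suppose that $M$ is a lattice in $N$. Let $\mathfrak v$ be the sum of the two simple
root spaces. The rational span of $\log M$ is a $b$-invariant $\Q$-form of the Lie
algebra of $N$. Applying $\Ad b-1$, we see that it is generated by $v$ and
$(\Ad b)v$ for some $v\in\mathfrak v$ outside both root spaces. The same holds for
$\log N(\Q)$, and the diagonal group is transitive on such vectors $v$. So we may
assume that $M\subseteq N(\Q)$. Now we approximate $z$ by points of $U(\Q)$ as
before.

In the remaining case $M$ is cocompact and not discrete, so it contains $U$. By
Lemma \ref{l:hyp}, either $M=N$ or $M=\exp(Y)U$ for a $b$-invariant lattice $Y$ in
$\mathfrak v$. The group $\exp(Y)U$ is the limit of the $b$-invariant lattices
$\exp(Y+\frac1{2i}[Y,Y])$ as $i\to\infty$. The group $N$ is the limit of the groups
$\exp(Y/i)U$.

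(5) Let $k=\Q(\cos(2\pi/m))$. A rotation of order $m$ can be realized over $k$ so
as to preserve a totally positive ternary form. Choose $\delta\in k$ positive at
the identical place and negative at all others, and regard the form as hermitian
over $k(\sqrt\delta)$. Its special unitary group gives a lattice in $G$ containing
the rotation. So all finite subgroups of $\SO(2)$ are approximable, and hence so is
$\SO(2)$.

(6) Let $\tau$ be a Salem number, $K=\Q(\tau)$ and $k=\Q(\tau+\tau^{-1})$. The
integral special unitary group of the standard hermitian form for $K/k$ is a
lattice in $G$ which contains $A(\tau)$. So every subgroup of $A(\tau)$ is
approximable. Let $\tau_n\to\theta$. If $\theta>1$, a subgroup of $A(\theta)$ is the
limit of the subgroups of $A(\tau_n)$ with the same exponents. If $\theta=1$, we
approximate a lattice of $A(1)\cong\R^2$ by rounding a basis into $A(\tau_n)$, and
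lattices are dense in $\Sub(\R^2)$.
\end{proof}

Part (6) with $\theta=2$ proves the claim made in Example \ref{e:two}.

\subsection{Necessity in bounded degree}

\begin{prop}\label{p:nonred}
Let $\Gamma_n\to\Lambda$ be lattices of bounded degree, and suppose that $\bL$ is
not reductive. Then almost all $\Gamma_n$ are nonuniform. Moreover, $\Lambda$ is
equivalent to a group of type {\rm(2)}, {\rm(3)} or {\rm(4)}, or to a nonthin
subgroup of $\SL_3(\Z)$.
\end{prop}

\begin{proof}
(i) \emph{Reduction to a parabolic subgroup.} Take any marking, and let $\bR$ be
the unipotent radical of $\bP$. Then $\pi(\bR)\ne1$, so $\sigma_n(\bR)\ne1$ for
large $n$. By \cite{BT}, the normalizer of a nontrivial unipotent $\Q$-subgroup
lies in a proper parabolic $\Q$-subgroup. So $\sigma_n(\bP)$ lies in such a
subgroup, and $\Gamma_n$ is nonuniform. By Proposition \ref{p:csp}, Lemma
\ref{l:key2} and Theorem \ref{th:notthin} apply. Passing to a subsequence, we may
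assume that the $\til\bH_n$ are all split or all unitary.

If $\bL^\circ$ is unipotent, we are in type (2). Otherwise some $h\in\Lambda$ has an
eigenvalue which is not a root of unity. For if not, Lemma \ref{l:eigen} would give
an identity $(g^e-1)^3=0$ on $\bL$. Choose $h_n\in\Gamma_n$ with $h_n\to h$, replace
these elements by their sixth powers, and add them to the marking. For large $n$
the eigenvalues of $h_n$ are those of $h$.

We claim that $\sigma_n(\bP)$ now lies in only one proper parabolic $\Q$-subgroup.
In the unitary case the $\Q$-rank is $1$, and a nontrivial rational unipotent
element lies in only one. In the split case $h_n$ has the eigenvalue $1$ and two
conjugate real irrational eigenvalues. So it preserves just one rational line and
one rational plane, and these are complementary. Their common stabilizer is
$\GL_2$, in which $h_n$ normalizes no nontrivial unipotent $\Q$-subgroup. Hence
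$\sigma_n(\bP)$ cannot preserve both. This proves the claim.

Let $Q_n$ be the group of real points of this parabolic subgroup. Adding any
convergent sequence $\gamma_n\in\Gamma_n$ to the marking, we conclude from
uniqueness that $\gamma_n\in Q_n$ for large $n$. Thus
\[\Gamma_n\cap Q_n\longrightarrow\Lambda.\]
Pass to a subsequence, conjugate by a convergent sequence in $\SO(3)$, and apply
the inverse transpose if necessary. We may then assume that $Q_n=Q$ is the upper
triangular group in the unitary case, and the stabilizer of the plane
$\R^2\times0$ in the split case.

(ii) \emph{The unitary case.} Let $K_n$ be the quadratic field of $\til\bH_n$. For
$\gamma\in\Gamma_n\cap Q$, the diagonal of $\gamma^3$ is
$(y,\bar y/y,1/\bar y)$ with $y$ a unit of $K_n$. So the diagonal of $\gamma^6$ is
$a(y^2)$. Applying this to the sixth power $h_n$, we see that $K_n$ is eventually
constant. Let $\epsilon$ be its fundamental unit. All the diagonals that occur then
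lie in one discrete group, which contains $\langle a(\epsilon)\rangle$ with finite
index. Hence $\Lambda\cap\langle a(\epsilon)\rangle N$ has finite index in
$\Lambda$, and $\Gamma_n\cap N\to\Lambda\cap N$.

Suppose that $\Lambda\cap N$ contains an element outside $U$, and let
$x_n\in\Gamma_n\cap N$ converge to it. The image of $\Gamma_n\cap N$ in $N/U$ is
discrete. By Lemma \ref{l:hyp}, $x_n$ and $h_nx_nh_n^{-1}$ are independent modulo
$U$. They are also bounded. So there is one compact set $C$ with
$N=C(\Gamma_n\cap N)$ for all large $n$. Therefore $\Lambda\cap N$ is cocompact in
$N$, and we are in type (4).

(iii) \emph{The split case.} An element $\gamma\in\Gamma_n\cap Q$ acts on
$\R^3/(\R^2\times0)$ by a scalar whose cube is a rational unit, hence by $\pm1$. In
rational coordinates $\gamma$ is a real multiple of a rational matrix, so it is
rational. Passing to subgroups of index at most $2$, we may work inside
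$\SL_2(\R)\ltimes\R^2$. Write $g\mapsto\bar g$ for the projection to $\SL_2(\R)$.
The image of each $\Gamma_n\cap(\SL_2(\R)\ltimes\R^2)$ is conjugate in $\GL_2(\R)$
to a subgroup of $\SL_2(\Z)$. So the image $\bar\Lambda$ has integral traces, and
traces are eventually constant along convergent sequences. The element $\bar h$ is
hyperbolic. Put $Y=\Lambda\cap\R^2$.

Suppose first that $\bar\Lambda$ is Zariski dense in $\SL_2$. Then
$\bL^\circ=\SL_2\ltimes\mathbb G_a^2$, since $\bL$ is not reductive. Choose
$g=\lim g_n$ in $\Lambda$ so that $\bar g$ and $\bar h$ have no common eigenvector.
Such a pair is determined up to conjugacy by $\tr\bar g$, $\tr\bar h$ and
$\tr\bar g\bar h$. So it is conjugate to $(\bar g_n,\bar h_n)$ for large $n$, and we
may assume that $\bar g,\bar h\in\SL_2(\Z)$. Every element of $\bar\Lambda$ pairs
integrally, under the trace form, with the basis $1,\bar g,\bar h,\bar g\bar h$ of
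$M_2(\Q)$. So $\bar\Lambda$ consists of rational matrices with bounded denominators,
and we may assume that $\bar\Lambda\subseteq\SL_2(\Z)$. The group $\Delta$ of Lemma
\ref{l:key2} meets the unipotent radical of $\bP'$, and any Levi $\Q$-subgroup, in
arithmetic subgroups. Hence $Y$ is cocompact in $\R^2$. Also, after conjugation by
a translation, $\Lambda$ contains a lattice $\Delta_0$ of $\SL_2(\R)$. This lattice
has finite index in $\SL_2(\Z)$, and $\Delta_0\ltimes Y$ has finite index in
$\Lambda$.

Suppose now that $\bar\Lambda$ is not Zariski dense. Then, for all $g=\lim g_n$ in a
subgroup of index at most $2$, the matrices $\bar g$ and $\bar h$ have a common
eigenvector. This means that $\tr[\bar g,\bar h]=2$. So the same is true of
$\bar g_n$ and $\bar h_n$ for large $n$. The two eigenlines of a hyperbolic element
of $\SL_2(\Z)$ are Galois conjugate. Therefore $\bar g_n$ commutes with $\bar h_n$,
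and $\bar g$ commutes with $\bar h$. As traces are integral,
$\langle\bar h\rangle$ has finite index in $\bar\Lambda$. After conjugation we have
$h\in\SL_2(\Z)$, and with $\Delta_0=\langle h\rangle$ the group $\Delta_0\ltimes Y$
has finite index in $\Lambda$. Since $\bL$ is not reductive, there is a nonzero
$v=\lim v_n$ in $Y$. For large $n$ the matrix $\bar v_n$ commutes with $\bar h_n$
and has trace $2$, so $v_n\in\R^2$. By Lemma \ref{l:hyp}, the bounded vectors $v_n$
and $\bar h_nv_n$ are independent. So again $Y$ is cocompact.

In both cases Lemma \ref{l:hyp} shows that $Y=\R^2$ or that $Y$ is a lattice. The
first alternative gives type (3). In the second, a conjugation makes $Y=\Z^2$, and
then $\Delta_0\ltimes Y\subseteq\SL_3(\Z)$.
\end{proof}

\subsection{Necessity in unbounded degree}

The idea of extracting Salem numbers by means of the following theorem of Amoroso
and David \cite{AD} is due to Fr\k{a}czyk and Pham \cite{FP}, who applied it to
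elements of small translation length.

\begin{prop}\label{p:ad}
There are $c,\kappa>0$ such that multiplicatively independent algebraic numbers
$\alpha,\beta$, generating a field of degree $D$, satisfy
$\hgt(\alpha)\hgt(\beta)\ge cD^{-1}(\log3D)^{-\kappa}$.
\end{prop}

\begin{prop}\label{p:salem}
Let $\Gamma_n\to\Lambda$ be lattices with $d_n=d(\Gamma_n)\to\infty$. Then $\Lambda$
is exceptional, or is equivalent to a group of type {\rm(2)}, {\rm(5)} or {\rm(6)}.
\end{prop}

\begin{proof}
(i) Take $T_n$ from Corollary \ref{c:wild} with $r_n=d_n^{1/5}$. Each $T_n$ is a
discrete subgroup of a Cartan subgroup, so it needs at most four generators. By
(BI) we may replace the $T_n$ by their subgroups of $e$-th powers for any fixed
$e$, passing to subsequences as needed. With $e=6$ we obtain
$T_n\subseteq\til\Gamma_n$, and $T_n$ is conjugate into $A(1)$ or into
$a(W(1))\times\SO(2)$. Let $k_n$ be the trace field, and let $\Omega_n$ be the group
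generated by the eigenvalues of $T_n$.

By $(*)$, an eigenvalue of a generator of $T_n$ has a proportion at most $1/d_n$ of
its conjugates off the unit circle. The logarithms of their moduli are $O(r_n)$. So
its height is $O(d_n^{-4/5})$. Two such eigenvalues generate a field of degree at
most $18d_n$. By Proposition \ref{p:ad} they are multiplicatively dependent when
$n$ is large. Thus the finitely generated group $\Omega_n$ has rank at most $1$.

(ii) Let $\sigma$ range over the automorphisms of $\overline\Q$ fixing $k_n$
pointwise. By $(*)$ they preserve $\Omega_n$. Suppose that $\tau\in\Omega_n$
satisfies $\tau>1$ and $\sigma(\tau)=\tau^{\pm1}$ for all $\sigma$. Then
$\tau+\tau^{-1}$ lies in $k_n$, and every nonidentical embedding of $k_n$ maps it
into $[-2,2]$. So it generates $k_n$, and $\tau$ is a Salem number of degree $2d_n$.

Assume that $T_n$ is infinite. If it is conjugate into $A(1)$, then $\Omega_n$ is
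infinite cyclic. Its generator $\tau_n>1$ is a Salem number by the above, and $T_n$
is conjugate into $A(\tau_n)$.

In the other case each element of $T_n$ has eigenvalues $\lambda e^{i\phi}$,
$\lambda e^{-i\phi}$, $\lambda^{-2}$. The modulus is injective on $\Omega_n$ modulo
torsion, and that quotient is infinite cyclic. So $\zeta=e^{2i\phi}$ is a root of
unity, and $|\sigma(\alpha)|=|\alpha|^{\pm1}$ for $\alpha\in\Omega_n$. Comparing
moduli in $(*)$, we obtain $\sigma(\lambda^2)=\lambda^{\pm2}$ and then
$\sigma(\zeta)=\zeta^{\pm1}$. Hence the numbers $\lambda^2$ form a group generated by
a Salem number $\tau_n$. The numbers $\zeta$ form a finite group, whose order $m_n$
satisfies $\cos(2\pi/m_n)\in k_n\subseteq\Q(\tau_n)$. After passing to squares,
$T_n$ is conjugate into the product of $\langle a(\tau_n)\rangle$ and the rotation
group of order $m_n$. If the $m_n$ are bounded, a further power returns us to the
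previous case.

(iii) Let $T=\lim T_n$. It is abelian and has finite index in $\Lambda$. We use two
elementary facts about abelian subgroups of $G$. One which contains an element with
a nonreal eigenvalue is conjugate into $a(W(1))\times\SO(2)$. One with only positive
eigenvalues is conjugate into $A(1)$, $a(W(1))\times U$ or $N$, as one sees from its
generalized eigenspaces. Along a subsequence, one of the following cases occurs.

\emph{The $T_n$ are finite, or $\tau_n\to\infty$.} Then all eigenvalues of $T$ have
modulus $1$. So $T$ is conjugate into $\SO(2)$ or is virtually unipotent. This gives
type (5) or (2).

\emph{The $T_n$ are conjugate into $A(\tau_n)$, and $\tau_n\to\theta<\infty$.} The
degrees of the $\tau_n$ tend to infinity, so $\theta\in\Sigma$. Let $\theta>1$. Along
a convergent sequence of elements, the exponents $j$ of the eigenvalues $\tau_n^j$
are eventually constant. The limit is annihilated by $\prod(X-\theta^j)$, the product
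being taken over the distinct exponents. So $T$ consists of semisimple elements and
is conjugate into $A(\theta)$. If $\theta=1$, then $1\in\Sigma_0$ and $T$ has positive
eigenvalues. So $T$ is exceptional, or is conjugate to a group of type (6) or (2).

\emph{We have $m_n\to\infty$ and $\tau_n\to\theta<\infty$.} Then $\theta\in\Sigma_0$.
The elements of $T$ have eigenvalues $\lambda e^{\pm i\phi}$, $\lambda^{-2}$ with
$\lambda\in W(\theta)$. If one of these is nonreal, then $T$ is conjugate into
$a(W(\theta))\times\SO(2)$. Otherwise a subgroup of finite index has eigenvalues
$\lambda,\lambda,\lambda^{-2}$. A subgroup of $A(1)$ with this property lies in one of
the three singular lines. So our subgroup is conjugate into
$a(W(\theta))\times U$ or into $N$.
\end{proof}

We can now state the second main result.

\begin{thmB}
Let $G=\SL_3(\R)$.
\begin{itemize}
\item[\rm(i)] A closed subgroup is commensurable with a limit of nonuniform lattices
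if and only if it is equivalent to a nonthin subgroup of a nonuniform lattice, or to
a group of type {\rm(2)}, {\rm(3)} or {\rm(4)}.
\item[\rm(ii)] Every limit of congruence lattices is exceptional or is equivalent to
a group of type {\rm(1)--(6)}. Conversely, every group of type {\rm(1)--(6)} is
commensurable with a limit of congruence lattices.
\item[\rm(iii)] For a limit $\Lambda$ of arbitrary lattices $\Gamma_n$ there is only
one further possibility: $\Lambda$ is thin, its Zariski closure is reductive, and
the $\Gamma_n$ are eventually cocompact, with $d(\Gamma_n)$ bounded and
$c(\Gamma_n)\to\infty$.
\end{itemize}
\end{thmB}

\begin{proof}
Sufficiency is Proposition \ref{p:list}. Let $\Gamma_n\to\Lambda$. If the degrees
are unbounded, apply Proposition \ref{p:salem} to a subsequence; this case cannot
occur in (i). Now let the degrees be bounded. If $\bL$ is not reductive, apply
Proposition \ref{p:nonred}. If $\bL$ is reductive and $\Lambda$ is not thin, apply
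Proposition \ref{p:reductive}. If $\Lambda$ is thin, then $c(\Gamma_n)\to\infty$ by
Theorem \ref{th:notthin}. By Proposition \ref{p:csp}, almost all $\Gamma_n$ are then
cocompact noncongruence lattices.
\end{proof}

The following consequence shows that any answer to Gelander's problem has to
involve the set $\Sigma$.

\begin{cor}\label{c:salem}
Let $\theta>1$. The group generated by $\mathrm{diag}(\theta,1,\theta^{-1})$ is
commensurable with a limit of lattices of $\SL_3(\R)$ if and only if some positive
power of $\theta$ is a quadratic unit, a Salem number, or a point of $\Sigma$.
\end{cor}

\begin{proof}
This group is not thin, and its nontrivial elements have eigenvalues of three
distinct moduli. So only the types (1) and (6) can occur. In type (1), a power of
the generator lies in some $\til\Gamma$. If $\til\bH$ is a norm one group over $\Q$,
its trace is an integer and we obtain a quadratic unit. In the unitary case, $(*)$
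gives a quadratic unit or a Salem number. For type (6), note that $\Sigma$ is closed
under powers, and equals $[1,\infty)$ if it contains $1$.

Conversely, the square of a quadratic unit is an eigenvalue in $\SL_2(\Z)$, so
Theorem \ref{th:suff} applies. The other two cases were treated in the proof of
Proposition \ref{p:list}.
\end{proof}

\begin{rem}\label{r:left}
Our classification is up to commensurability; we have not decided which members of
each class are limits. In this sense Main Theorem B settles Gelander's problem for
nonuniform lattices. For cocompact lattices it reduces the problem to three open
questions of number theory. Serre's conjecture, in the form that the congruence
kernel obeys the bound used in Proposition \ref{p:csp}, would exclude the extra
possibility in (iii). The relative Lehmer conjecture would exclude the exceptional
groups. It would then remain to identify $\Sigma$, which is expected to be the set
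of Pisot numbers.
\end{rem}

\end{document}
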